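\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Leb}{Leb}

\begin{document}

\title[A strong law for the zero-range in the rarefaction fan]{A strong law for the second class particle of the asymmetric zero-range in the rarefaction fan}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study nearest-neighbor asymmetric zero-range processes on $\Z$ started from a decreasing step of product measures, with a left density that may be infinite. For \emph{every} non-decreasing Lipschitz rate function we prove that a second class particle has an asymptotic speed \emph{almost surely}, with a polynomial rate of convergence. The jumps may be partially asymmetric, and neither the rate function nor the flux is assumed to be concave. We compute the law of the speed when the jumps are totally asymmetric, when the left density is infinite, and when the rate is constant. The main ingredient is an exponential bound on the probability that a second class particle in equilibrium leaves its characteristic. It comes from a weighted energy estimate and uses no exact solvability.
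\end{abstract}

\maketitle

\section{Introduction}

On the Euler scale, the density of an asymmetric attractive particle system solves a scalar conservation law \cite{R91}. Small perturbations of the solution travel along characteristics. The smallest perturbation of the particle system is one extra particle, called a second class particle, and it is expected to do the same. In a rarefaction fan a whole interval of characteristics leaves the origin. The particle should then select one of them at random and follow it forever.

This paper proves that statement for the asymmetric zero-range process (azrp). In this process a site holding $k$ particles sends one of them to the right at rate $pg(k)$ and to the left at rate $qg(k)$, where $p+q=1$ and $p>q$. The function $g$ is non-decreasing and Lipschitz. The initial law is a product measure with density $\rho$ on the negative sites and density $\lambda<\rho$ on the others. We write $X_t$ for the position of the second class particle.

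We first recall what is known for exclusion processes. Ferrari and Kipnis \cite{FK} found the limit law of $X_t/t$ for totally asymmetric jumps, and Ferrari, Gon\c calves and Martin \cite{FGM} did so for partially asymmetric jumps. General initial conditions are treated in \cite{CP} and, for partially asymmetric jumps and convergence in distribution, in the recent paper \cite{BD}. Almost sure convergence is harder, since one has to exclude a slow drift from one characteristic to another. For totally asymmetric jumps it was proved in \cite{MG,FP,FMP} through last passage percolation. Aggarwal, Corwin and Ghosal \cite{ACG} proved it for partially asymmetric jumps and the fully packed step, and Drillick and Haunschmid-Sibitz \cite{DH} proved it for the stochastic six-vertex model. These two works use tail bounds that come from exact formulas.

For the azrp, Gon\c calves \cite[Theorem 2.2]{G} proved that $X_t/t$ converges in distribution when $\rho=\infty$, $\lambda=0$, and the flux is bounded and concave. Bal\'azs and Nagy \cite{BN} obtained convergence in distribution for a wide class of attractive systems with finite densities and general flux, for a particular law of the occupation at the origin. Almost sure convergence was proved in \cite[Theorem 2.4]{G} and \cite{ABGM} for $p=1$ and $g(k)=\one\{k\ge1\}$, by a mapping to the exclusion process. Apart from independent random walks, we know of no other zero-range process for which it had been established in the fan. Away from the fan, laws of large numbers are given in \cite{R95,BKS}. The second of these papers rests on a hypothesis of microscopic concavity. Among zero-range processes it is verified there for $p=1$ and concave $g$ with geometrically decreasing increments.

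Here we prove almost sure convergence for all $g$ and $p$ as above and all $0\le\lambda<\rho\le\infty$, with $g$ bounded if $\rho=\infty$. The result holds simultaneously for all finite perturbations of the initial configuration. The flux need not be concave, so the fan may contain shocks. We also obtain a rate of convergence, a strong law for the current across the particle, and formulas for the law of the speed. Our exponents are not expected to be optimal, and for a general rate function with $q>0$ and $\rho<\infty$ we only obtain linear identities for that law.

The proof has three parts. First, in equilibrium the second class particle deviates from the characteristic speed by $\eps$ with probability at most $C\eps^{-3}e^{-c\eps^4t}$. Second, this probability is small enough to survive a union bound over \emph{all} ways of adding or removing a small density of particles. The particle therefore follows the characteristic in any environment that is close to equilibrium in $\ell^1$. This replaces microscopic concavity. Third, a quantitative hydrodynamic limit shows that the fan is such an environment outside a small set of directions.

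Several tools have antecedents. The energy estimate uses exponential weights as in \cite{D}, attached to martingale increments as in the cutoff estimate of \cite{JLQY} for the symmetric zero-range. What is added here is an argument that extracts the exact characteristic speed from such an estimate. For the exclusion process, a sharper tail bound in equilibrium is proved in \cite{LS}. Deriving a strong law from quantitative hydrodynamics on successive time scales is the strategy of \cite{MG,ACG}. Our hydrodynamic estimate is a comparison argument for monotone schemes, in the spirit of \cite{CL,R02}. The law of the speed is found by the differentiation and translation arguments of \cite{FK,FGM,G,BN}.

The paper is organized as follows. Section 2 describes the process, its hydrodynamics and the couplings, and states the results. Section 3 proves the estimate in equilibrium, Section 4 proves the strong law, and Section 5 identifies the law of the speed.

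\section{Statement of results}

\subsection{The dynamics}

\subsubsection{Asymmetric zero-range}
Let $\N_0=\{0,1,\dots\}$ and let $g:\N_0\to[0,\infty)$ be non-decreasing and Lipschitz, with $g(0)=0<g(1)$. Put $g(\infty)=\sup g$ and $\kappa=p-q$. Fix $G\ge1$ such that $g(k+1)-g(k)\le G$ for all $k$, and such that $g\le G$ if $g$ is bounded. With $\delta_y$ denoting one particle at $y$, the generator is
\[
\mathcal Lf(\zeta)=\sum_{y\in\Z}g(\zeta(y))\big[pf(\zeta-\delta_y+\delta_{y+1})+qf(\zeta-\delta_y+\delta_{y-1})-f(\zeta)\big].
\]
Attach to each site $y$ two independent Poisson processes on $(0,\infty)^2$, with intensities $p$ and $q$. We call them the clocks. At a point $(t,\ell)$ of the first (second) one, a particle jumps from $y$ to the right (left) if $\ell\le g(\xi_{t-}(y))$. This defines the process for finite configurations. If $\sum_y\zeta(y)e^{-|y|}<\infty$, the process started from $\zeta$ is the increasing limit of those started from $\zeta\one_{[-n,n]}$; see \cite{A}. If $g$ is bounded, the usual graphical construction applies to every configuration, and we allow $\zeta(y)=\infty$, with $\infty\pm1=\infty$. All processes below use the same clocks.

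\subsubsection{Invariant measures}
For $0\le\ph<g(\infty)$, the product measure with marginals proportional to $\ph^k/g(k)!$, where $g(k)!=g(1)\cdots g(k)$, is invariant \cite{A}. Its density is a smooth function of $\ph$ with positive derivative, and maps $[0,g(\infty))$ onto $[0,\infty)$. Let $\tilde g$ be the inverse function, and put $\tilde g(\infty)=g(\infty)$. We write $\mu_\theta$ for the measure with density $\theta$, and also for its marginals. Under $\mu_\theta$, with $\ph=\tilde g(\theta)$,
\begin{equation}\label{ibp}
\E[g(\zeta(y))f(\zeta)]=\ph\,\E[f(\zeta+\delta_y)].
\end{equation}
Let $\chi=\Var\zeta(0)$. Then $\tilde g'(\theta)=\ph/\chi=\Cov(g(\zeta(0)),\zeta(0))/\chi\le G$.

For $0<\theta\le M$, with constants depending only on $g$ and $M$, we have
\begin{equation}\label{onesite}
c\le\ph/\chi\le C,\qquad \Var g(\zeta(0))\le G\ph,
\end{equation}
and, for functions $\psi$ of one site,
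\begin{equation}\label{poinc}
\Var\psi(\zeta(0))\le C\ph\,\E\big[(\psi(\zeta(0)+1)-\psi(\zeta(0)))^2\big].
\end{equation}
The bounds \eqref{onesite} follow from the continuity and positivity of $\tilde g'$ on $[0,M]$ and from \eqref{ibp}. For \eqref{poinc}, write $\psi(k)-\psi(0)=\sum_{i\ge1}\one\{k\ge i\}(\psi(k-i+1)-\psi(k-i))$ and apply Minkowski's inequality. It suffices to note that $\mu_\theta(j+i)\le\mu_\theta(j)\ph^i/g(i)!$ and $\sum_{i\ge1}(\ph^i/g(i)!)^{1/2}\le C\sqrt\ph$.

The measures $\mu_\theta$ have exponential tails, uniformly in $\theta\le M$, and increase stochastically with $\theta$. Using one uniform variable per site, we realize configurations $\eta^\theta_0$ with law $\mu_\theta$ that are non-decreasing in $\theta$. Let $\eta^\theta_t$ be the corresponding stationary processes. Given $0\le\lambda<\rho\le\infty$, with $g$ bounded if $\rho=\infty$, the step initial condition is
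\begin{equation}\label{step}
\xi_0(x)=\eta_0^\rho(x)\quad(x<0),\qquad \xi_0(x)=\eta^\lambda_0(x)\quad(x\ge0),
\end{equation}
where $\eta^\infty_0\equiv\infty$.

\subsection{Hydrodynamic limit}
The flux is $F=\kappa\tilde g$, and the hydrodynamic equation is $\partial_t\varrho+\partial_xF(\varrho)=0$. For $\kappa>0$, its entropy solution with the step as initial datum is $\varrho(t,x)=u(x/t)$, where $u(v)$ is the smallest maximizer in
\begin{equation}\label{hopf}
h(v)=\max\{F(\theta)-\theta v:\ \lambda\le\theta\le\rho,\ \theta<\infty\}.
\end{equation}
If $\rho=\infty$ we only consider $v>0$. The function $u$ is non-increasing and right-continuous, $h$ is convex, and $h'=-u$ almost everywhere.

The microscopic counterpart of $h$ is the height function. Let $J_t(x)$ be the net number of jumps from $x-1$ to $x$ up to time $t$. Define $H_t(x)=H_0(x)+J_t(x)$, where $H_0(0)=0$ and $H_0(x)-H_0(x+1)=\xi_0(x)$. Then $H_t(x)-H_t(x+1)=\xi_t(x)$ at all times. If $\rho=\infty$, we set $H_t(x)=\infty$ for $x<0$. The height function of $\eta^\theta$ is denoted by $H^\theta$.

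\subsection{Characteristics}
The characteristic speed at density $\theta$ is $F'(\theta)$. The edges of the fan are
\[
v_-=\inf_{\lambda\le\theta<\rho}\frac{F(\rho)-F(\theta)}{\rho-\theta},\qquad
v_+=\sup_{\lambda<\theta<\rho}\frac{F(\theta)-F(\lambda)}{\theta-\lambda},
\]
with $v_-=0$ if $\rho=\infty$. We have $0\le v_-\le v_+\le G$ and $v_+>0$, and $v_->0$ if $\rho<\infty$. For $v_-<v<v_+$ the maximizers in \eqref{hopf} are interior points. Hence, whether or not $F$ is concave,
\begin{equation}\label{char}
\begin{aligned}
&F'(u(v))=v&&\text{for } v_-<v<v_+,\\
&u(v)=\lambda\ \text{ and }\ F'(\lambda)\le v_+&&\text{for } v>v_+,\\
&u(v)=\rho\ \text{ and }\ F'(\rho)\ge v_-&&\text{for } v<v_-,\text{ if }\rho<\infty.
\end{aligned}
\end{equation}

\subsection{Couplings and discrepancies}
The processes started from $\zeta$ and $\zeta+\delta_y$ differ by one particle. This is the \emph{second class particle added to $\zeta$ at $y$}. When at $x$, it uses the clock points at $x$ with $g(\xi_{t-}(x))<\ell\le g(\xi_{t-}(x)+1)$. So its jump rate is at most $G$, and each jump is to the right with probability $p$. If it reaches a site with infinitely many particles, it stays there. Comparison with a Poisson process gives
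\begin{equation}\label{speed}
\PP(\text{it makes at least $n$ jumps in a given time interval of length }s)\le e^{2Gs-n}.
\end{equation}

For $x\in\Z$ and $s\ge1$ we use throughout the notation
\[
r=\lceil6Gs\rceil,\qquad\Lambda_{x,s}=\{x-r,\dots,x+r-1\}.
\]

\begin{lemma}\label{local}
Let $\zeta$ be a random configuration independent of the clocks. Suppose that $\sup_z\E\zeta(z)\le M$ or that $g$ is bounded. With probability at least $1-C(M)e^{-s}$, the processes started from $\zeta$ and from $\zeta\one_{\Lambda_{x,s}}$ agree on $[x-r/2,x+r/2]$ during $[0,s]$, they have the same current $J_s(x)$, and the second class particles added to them at $x$ coincide during $[0,s]$.
\end{lemma}

\begin{proof}
Add the particles outside $\Lambda_{x,s}$ one at a time. By \eqref{speed}, the probability that one of the resulting discrepancies visits $[x-r/2,x+r/2]$ is at most
\[
\sum_{|z-x|\ge r}\E\zeta(z)\,e^{2Gs+r/2-|z-x|}\le Ce^{-s}.
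\]
If $g$ is bounded, each end of the interval of agreement moves inwards at rate at most $G$, which gives the same bound. The remaining assertions follow, because by \eqref{speed} the particle added at $x$ leaves $[x-r/2,x+r/2]$ with probability at most $e^{-s}$.
\end{proof}

The following properties of the coupling are classical; see for instance \cite{A,BGRS}.

\begin{lemma}\label{mono}
Let $\zeta_t,\zeta'_t$ be two coupled processes, with height functions $H,H'$ defined up to additive constants.
\begin{itemize}
\item[(a)] The order $\zeta\le\zeta'$ is preserved, and $\|\zeta_t-\zeta'_t\|_1$ does not increase.
\item[(b)] If $H_0\le H'_0+c$ on $\Z$, then $H_t\le H'_t+c$ on $\Z$ for all $t$.
\item[(c)] If initially every site where $\zeta>\zeta'$ lies to the left of every site where $\zeta<\zeta'$, then this remains true at all times.
\end{itemize}
\end{lemma}

\begin{proof}
By truncation it suffices to check each jump. A jump from $x$ made by $\zeta$ alone requires $\zeta(x)>\zeta'(x)$, and moves one unit of this excess to a neighboring site. The symmetric statement holds for $\zeta'$. This gives (a) and (c). For (b), take $c$ to be an integer. If $H(x)=H'(x)+c$, then $\zeta(x-1)\le\zeta'(x-1)$ and $\zeta(x)\ge\zeta'(x)$. So $H(x)$ cannot go up without $H'(x)$, and $H'(x)$ cannot go down without $H(x)$.
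\end{proof}

\subsection{Statement of results}
We begin with the estimate in equilibrium, which is valid for every $p\in[0,1]$.

\begin{theorem}\label{equil}
For each $M<\infty$ there are $c,C>0$ with the following property. Let $0<\theta\le M$, and let $X$ be the second class particle added at the origin to a configuration with law $\mu_\theta$. Then, for all $t\ge0$ and $0<\eps\le1$,
\[
\PP\big(|X_t-F'(\theta)t|>\eps t\big)\le C\eps^{-3}e^{-c\eps^4t}.
\]
\end{theorem}

The next theorem is our main result. Consider a second class particle $X$ added to a process with height function $H'$. We denote by $J_2(t)=H'_t(X_t)-H'_0(X_0)$ the current of first class particles across it.

\begin{theorem}\label{main}
Let $p>q$ and $0\le\lambda<\rho\le\infty$, with $g$ bounded if $\rho=\infty$. Let $\xi_0$ be given by \eqref{step}. Almost surely, the following holds for every $y\in\Z$ and every configuration $\xi'_0$ obtained from $\xi_0$ by adding or removing finitely many particles. If $X$ is the second class particle added to $\xi_0'$ at $y$, then
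\[
U=\lim_{t\to\infty}\frac{X_t}{t}\quad\text{exists and belongs to }[v_-,v_+].
\]
If $U>0$, which is always the case when $\rho<\infty$, then
\[
X_t=Ut+O(t^{99/100})\qquad\text{and}\qquad\lim_{t\to\infty}\frac{J_2(t)}t=F(u(U))-U\,u(U).
\]
\end{theorem}

Let $U^y$ be the speed of the particle $X^y$ added at $y$ to $\xi_0$ itself. If $\rho=\infty$, then $U^{-1}=0$.

\begin{theorem}\label{law}
Under the assumptions of Theorem \ref{main}, for every $v>0$,
\begin{equation}\label{lawid}
p\,\PP(U^0>v)-q\,\PP(U^{-1}>v)=\frac{F(u(v))-F(\lambda)}{\tilde g(\rho)-\tilde g(\lambda)}.
\end{equation}
This determines the law of $U^0$ if $p=1$ or $\rho=\infty$. If $\rho=\infty$, the event $\{U^0=0\}$ has probability $q/p$, and it coincides almost surely with the event that $X^0$ is trapped at the site $-1$.
\end{theorem}

For the constant rate we can treat the remaining case as well. For $p=1$ the next formula reduces to the one in \cite[Theorem 2.4]{G}.

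\begin{corollary}\label{const}
Let $g(k)=\one\{k\ge1\}$, $p>q$ and $0\le\lambda<\rho<\infty$. Then $v_-=\kappa/(1+\rho)^2$ and $v_+=\kappa/(1+\lambda)^2$. For $v\in[v_-,v_+]$ we have $u(v)=\sqrt{\kappa/v}-1$ and
\[
\PP(U^0>v)=\frac{u(v)-\lambda}{p\rho-q\lambda}\left(q+\frac{\kappa\rho(1+\rho)}{(\rho-\lambda)(1+u(v))}\right).
\]
\end{corollary}

\begin{remark}
Take $\rho=\infty$ and $\lambda=0$, as in \cite[Theorem 2.2]{G}. Then $J_2(t)=\sum_{x\ge X_t}\xi_t(x)$. Theorems \ref{main} and \ref{law} say that $X^0_t/t$ converges almost surely and that $\PP(U^0\le v)=1-F(u(v))/(pg(\infty))$ for $v>0$, with no concavity assumption. In \cite{G} the limit of $J_2(t)/t$ for $p<1$ is stated to be $+\infty$. This describes only the trapping event. On its complement, which has probability $1-q/p$, the limit is finite.
\end{remark}

\begin{remark}
Let $g$ be bounded. Place an infinite column of particles on each site, with priority decreasing upwards within a column and from each column to the next one on its right. The particle with $i$ others below it at $z$ is the second class particle added at $z$ to $\infty\cdot\one_{(-\infty,z)}+i\delta_z$. By Theorem \ref{main}, almost surely all these particles have a speed. So the speed process, constructed in \cite{ABGM} for the constant rate and $p=1$, exists for every bounded $g$ and every $p>q$.
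\end{remark}

\section{Proof of Theorem \ref{equil}}

Reflection of the lattice exchanges $p$ and $q$, and the argument below does not use the sign of $\kappa$. So it is enough to bound $\PP(X_t>(V+\eps)t)$, where $V=F'(\theta)=\kappa\ph/\chi$. Norms and scalar products are those of $L^2(\mu_\theta)$. Constants without a subscript $t$ depend only on $g$ and $M$.

Put $\partial_yf(\zeta)=f(\zeta+\delta_y)-f(\zeta)$ and $\nabla_y=\partial_{y+1}-\partial_y$. We study the function
\[
f=f_t,\qquad f_t(\zeta)=\E[\xi_t(0)\mid\xi_0=\zeta]-\theta,
\]
which has mean zero. The quantity $\partial_yf_t(\zeta)$ is the probability that the particle added to $\zeta$ at $y$ is at the origin at time $t$. Hence $0\le\partial_yf_t\le e^{2Gt-|y|}$ by \eqref{speed}, and $|\mathcal Lf_t(\zeta)|\le C_t\sum_y\zeta(y)e^{-|y|}$. The backward equation $f_t=f_0+\int_0^t\mathcal Lf_\tau\,d\tau$ holds for finite configurations. By dominated convergence it holds $\mu_\theta$-almost surely and in $L^2$.

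\subsection{An energy identity}
Suppose that $|\partial_y\psi|\le C_te^{-|y|}$. By \eqref{ibp}, the jumps across the bond $\{y,y+1\}$ contribute
\[
p\ph\langle\psi+\partial_y\psi,\nabla_yf\rangle-q\ph\langle\psi+\partial_{y+1}\psi,\nabla_yf\rangle
\]
to $\langle\psi,\mathcal Lf\rangle$. Since $\sum_y\nabla_yf=0$, we obtain
\begin{equation}\label{form}
\langle\psi,\mathcal Lf\rangle=\ph\sum_y\langle p\,\partial_y\psi-q\,\partial_{y+1}\psi,\nabla_yf\rangle .
\end{equation}

Let $\Pi_x$ be the conditional expectation given $(\zeta(y))_{y\le x}$, and let $\Delta_x=\Pi_x-\Pi_{x-1}$. These are orthogonal projections, and the $\Delta_x$ are mutually orthogonal. Set
\[
\mathcal E_x=\|\Pi_xf\|^2,\qquad e_x=\|\Delta_xf\|^2=\mathcal E_x-\mathcal E_{x-1},\qquad a_x=\Pi_x\partial_xf,\qquad b_x=\Delta_xa_x .
\]
We apply \eqref{form} to $\psi=\Pi_xf$. With $d_y=\Pi_x\partial_yf$, we have $\partial_y\psi=d_y$ for $y\le x$ and $\partial_y\psi=0$ for $y>x$. Thus
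\[
\tfrac12\,\mathcal E_x'=\ph\sum_{y<x}\langle pd_y-qd_{y+1},d_{y+1}-d_y\rangle+p\ph\langle d_x,d_{x+1}-d_x\rangle
\]
for almost every $t$. Now $pd_y-qd_{y+1}=-\frac12(d_{y+1}-d_y)+\frac\kappa2(d_{y+1}+d_y)$, and the terms containing $\kappa$ telescope. Therefore
\begin{equation}\label{energy}
\mathcal E_x'=-\ph\sum_{y<x}\|\Pi_x\nabla_yf\|^2+\kappa\ph\|a_x\|^2+2p\ph\langle a_x,\Pi_x\nabla_xf\rangle .
\end{equation}

Fix $0<\gamma\le1$, let $w_x=e^{-\gamma x}$, and define
\begin{gather*}
W=\sum_xw_x\mathcal E_x,\qquad S=\sum_xw_xe_x=(1-e^{-\gamma})W,\\
A=\ph\sum_xw_x\|a_x\|^2,\qquad B=\ph\sum_xw_x\|b_x\|^2,\qquad D=\ph\sum_yw_y\|\Pi_{y+1}\nabla_yf\|^2 .
\end{gather*}
By \eqref{poinc}, $e_x\le C_te^{-2|x|}$. Also $\mathcal E_x=\sum_{y\le x}e_y$, because $f$ has mean zero and $\mu_\theta$ has a trivial tail. So $\mathcal E_x$ and the right side of \eqref{energy} are bounded by $C_t\min(1,e^{2x})$, with $C_t$ locally bounded. All the series therefore converge, and $W$ may be differentiated term by term. The norm $\|\Pi_x\nabla_yf\|$ is non-decreasing in $x$, and $\sum_{x>y}w_x\ge w_y/(2\gamma)$. Hence \eqref{energy} gives
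\begin{equation}\label{W1}
W'\le-\frac D{2\gamma}+\kappa A+2\sqrt{AD}.
\end{equation}

\subsection{Recovering the characteristic speed}
We show that $\kappa A$ is close to $VS$, up to an error controlled by $D$. This rests on two inequalities. The first says that $a_x$ depends little on $\zeta(x)$:
\begin{equation}\label{B}
B\le\frac6nA+6nD\qquad\text{for all integers }1\le n\le1/\gamma .
\end{equation}
Indeed, for $1\le j\le n$,
\[
b_x=\Delta_x\partial_xf=\Delta_x\partial_{x+j}f-\sum_{y=x}^{x+j-1}\Delta_x\nabla_yf .
\]
Taking squared norms and averaging over $j$, we get
\[
\|b_x\|^2\le\frac2n\sum_{y=x+1}^{x+n}\|\Delta_x\partial_yf\|^2+2n\sum_{y=x}^{x+n-1}\|\Delta_x\nabla_yf\|^2 .
\]
Multiply by $\ph w_x$, use that $w_x\le3w_y$ in both sums, and sum over $x$. By orthogonality, $\sum_{x\le y}\|\Delta_x\partial_yf\|^2\le\|a_y\|^2$ and $\sum_{x\le y}\|\Delta_x\nabla_yf\|^2\le\|\Pi_{y+1}\nabla_yf\|^2$. This proves \eqref{B}.

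The second inequality is
\begin{equation}\label{AS}
\big|\sqrt A-\sqrt{\ph S/\chi}\,\big|\le C\sqrt B .
\end{equation}
To prove it, write $\Delta_xf=(\zeta(x)-\theta)\,\Pi_{x-1}a_x+R_x$. The function $R_x$ depends only on the sites up to $x$. It satisfies $\Pi_{x-1}R_x=0$ and $\partial_xR_x=a_x-\Pi_{x-1}a_x=b_x$. Applying \eqref{poinc} in the variable $\zeta(x)$ gives $\|R_x\|^2\le C\ph\|b_x\|^2$. The other term has norm $\sqrt\chi\,\|a_x-b_x\|$. By \eqref{onesite},
\[
\big|\sqrt{e_x}-\sqrt\chi\,\|a_x\|\big|\le C\sqrt\ph\,\|b_x\| .
\]
Now \eqref{AS} follows from the triangle inequality in $\ell^2(w)$ and \eqref{onesite}.

From \eqref{AS} we have $A\le C(S+B)$. Inserting this in \eqref{B}, we find $n_0$ such that, for $n_0\le n\le1/\gamma$,
\[
B\le C(S/n+nD),\qquad A\le C(S+nD).
\]
Consequently
\begin{align*}
|A-\ph S/\chi|&\le C\sqrt B\,(\sqrt S+\sqrt B)\le C(n^{-1/2}S+n^{1/2}B)\le C(n^{-1/2}S+n^{3/2}D),\\
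2\sqrt{AD}&\le n^{-1/2}A+n^{1/2}D\le C(n^{-1/2}S+n^{1/2}D).
\end{align*}
So \eqref{W1} becomes
\begin{equation}\label{W2}
W'\le(V+C_1n^{-1/2})S+\Big(C_1n^{3/2}-\frac1{2\gamma}\Big)D .
\end{equation}

\subsection{Conclusion}
Take $n=\lceil C_2\eps^{-2}\rceil$, with $C_2$ so large that $n\ge n_0$ and $C_1n^{-1/2}\le\eps/4$. Then take $\gamma=c_1\eps^3$, with $c_1$ so small that
\[
\gamma n\le1,\qquad 2C_1n^{3/2}\gamma\le1,\qquad(1-e^{-\gamma})(V+\eps/4)\le\gamma(V+\eps/2).
\]
By \eqref{W2}, $S'\le\gamma(V+\eps/2)S$. Since $S=\chi$ at time $0$,
\[
e_{-x}\le e^{-\gamma x}S\le\chi\,e^{-\gamma(x-(V+\eps/2)t)} .
\]
The function $g(\zeta(-x))-\ph$ lies in the range of $\Delta_{-x}$. Translation invariance, \eqref{ibp} and \eqref{onesite} then give
\[
\PP(X_t=x)=\E\,\partial_{-x}f=\frac1\ph\big\langle g(\zeta(-x))-\ph,\Delta_{-x}f\big\rangle\le\sqrt{\frac{Ge_{-x}}\ph}\le Ce^{-\gamma(x-(V+\eps/2)t)/2}.
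\]
The sum over $x>(V+\eps)t$ is at most $C\gamma^{-1}e^{-\gamma\eps t/4}$, which proves the theorem. \qed

\section{Proof of Theorem \ref{main}}

Consider events depending on a large parameter $T$. We say that they hold \emph{with overwhelming probability} (w.o.p.) if, for every $m$, they fail with probability at most $C_mT^{-m}$, uniformly in the other indices. An intersection of polynomially many such events also holds w.o.p.

\subsection{Perturbations of equilibrium}

\begin{proposition}\label{stab}
For each $M<\infty$ there are $c,C>0$ such that the following holds for all large $s$, all $\theta\in[1/s,M]$ and all $\eps\in(0,1]$. Let $\Lambda=\Lambda_{0,s}$. Let $(\eta,\zeta)$ be any random pair of configurations independent of the clocks, such that $\eta$ has law $\mu_\theta$ and $\zeta$ is supported in $\Lambda$. Let $X$ be the second class particle added to $\zeta$ at the origin. Then
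\[
\PP\Big(\|\zeta-\eta\one_\Lambda\|_1\le\frac{c\,\eps^4s}{\log s},\ \ |X_s-F'(\theta)s|>\eps s\Big)\le C\eps^{-3}e^{-c\eps^4s}.
\]
\end{proposition}

\begin{proof}
For $\sigma\in\N_0^\Lambda$, let $b(\sigma)$ be the probability that $|X_s-F'(\theta)s|>\eps s$ when the initial configuration is $\sigma$. Write $\mu$ for the law of $\eta\one_\Lambda$. By Theorem \ref{equil} and Lemma \ref{local}, there is $c_0\in(0,1]$ such that
\[
\sum_\sigma\mu(\sigma)b(\sigma)\le C\eps^{-3}e^{-c_0\eps^4s}.
\]
Let $k=\lfloor c\eps^4s/\log s\rfloor\le s$. The event $\max_\Lambda\eta>s$ has probability exponentially small in $s$, so we discard it.

Suppose that $\max\sigma'\le s$ and $\|\sigma-\sigma'\|_1\le k$. Then $\sigma$ is reached from $\sigma'$ by at most $k$ additions or removals of a particle, with all occupations at most $2s$. Each step multiplies the $\mu$-weight by $\ph/g(j)$ or $g(j)/\ph$, for some $1\le j\le2s$. As $\ph\ge1/(Cs)$, each factor is at least $1/(Cs^2)$. Hence $\mu(\sigma')\le(Cs^2)^k\mu(\sigma)$. Moreover, each $\sigma$ is within distance $k$ of at most $(2|\Lambda|+1)^k\le(Cs)^k$ configurations $\sigma'$. The remaining probability is therefore at most
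\[
\sum_{\sigma':\,\max\sigma'\le s}\mu(\sigma')\sum_{\sigma:\,\|\sigma-\sigma'\|_1\le k}b(\sigma)\le(Cs^3)^k\sum_\sigma\mu(\sigma)b(\sigma)\le C\eps^{-3}e^{(4c-c_0)\eps^4s}.
\]
It suffices to choose $c\le c_0/5$ small enough.
\end{proof}

\subsection{A rate in the hydrodynamic limit}
We need a rough bound in equilibrium.

\begin{lemma}\label{stat}
For $m\ge2$, $\theta\le M$, $s,t\ge0$ and $x,y\in\Z$,
\[
\big\|H^\theta_{t+s}(x)-H^\theta_t(y)-sF(\theta)+\theta(x-y)\big\|_{L^m}\le C(m,M)\,(1+s+|x-y|)^{1/2}.
\]
\end{lemma}

\begin{proof}
Spatial increments of $H^\theta_t$ are sums of i.i.d.\ variables with exponential tails. By stationarity it remains to bound $J_s(0)-sF(\theta)$ for $\eta^\theta$. Let $n=\lfloor s\rfloor+1$. For $0\le z<n$, the difference
\[
J_s(0)-J_s(z)=\sum_{0\le y<z}\big(\eta^\theta_s(y)-\eta^\theta_0(y)\big)
\]
has norm at most $C\sqrt n$. Next, $J_s(z)$ is the sum of
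\[
\int_0^s\big[pg(\eta^\theta_\tau(z-1))-qg(\eta^\theta_\tau(z))\big]d\tau
\]
and a martingale with unit jumps. The bracket of this martingale is the same integral with $+q$ in place of $-q$. By the Burkholder--Rosenthal inequality the martingale has norm at most $C\sqrt n$. Finally, at each time $\tau$, the average of the integrand over $0\le z<n$ differs from $F(\theta)$ by at most $C/\sqrt n$ in norm. Averaging over $z$ finishes the proof.
\end{proof}

\begin{proposition}\label{hydro}
Let $I$ be a compact interval, contained in $(0,\infty)$ if $\rho=\infty$. Uniformly over integers $x$ with $x/t\in I$, w.o.p.\ as $t\to\infty$,
\[
|H_t(x)-t\,h(x/t)|\le t^{4/5}.
\]
\end{proposition}

\begin{proof}
If $\rho<\infty$, put $M=\rho$ and $\hat F=F$. If $\rho=\infty$, choose $M$ with $(M-\lambda)\min I>pg(\infty)$, and put $\hat F=F$ on $[\lambda,M)$ and $\hat F(M)=pg(\infty)$. In the latter case, for $v\in I$ and $\theta\ge M$,
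\[
F(\theta)-\theta v\le pg(\infty)-\theta v<-\lambda v\le h(v).
\]
Let $\bar F$ be the least concave majorant of $\hat F$ on $[\lambda,M]$. In both cases $\bar F$ is continuous, $\bar F\ge F$, and
\begin{equation}\label{envelope}
u(v)\le M,\qquad h(v)=\max_{\lambda\le\theta\le M}\{\bar F(\theta)-\theta v\}\qquad(v\in I).
\end{equation}

For the lower bound take $\theta=u(x/t)$. By \eqref{step}, $H_0\ge H_0^\theta$. So $H_t(x)\ge H^\theta_t(x)$ by Lemma \ref{mono}(b), and Lemma \ref{stat} concludes.

For the upper bound we compare $H$ with a smoothed version of $th(x/t)$. Set
\[
n=\lceil\sqrt t\,\rceil,\qquad s=t/n,\qquad t_j=js,\qquad L=t^{3/4},\qquad\alpha=t^{27/100},
\]
and
\[
\Psi(\tau,y)=\max_{\lambda\le\theta\le M}\{\tau\bar F(\theta)-\theta y-L\theta^2/2\}.
\]
If $\theta$ is the maximizer at $(\tau,y)$, then
\begin{align}
\Psi(\tau+s,y)&\ge\Psi(\tau,y)+sF(\theta),\label{psi1}\\
\Psi(\tau,z)&\le\Psi(\tau,y)-\theta(z-y)+(z-y)^2/(2L).\label{psi2}
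\end{align}
The first inequality holds because $\bar F\ge F$. For the second, concavity of $\bar F$ shows that the expression maximized in $\Psi(\tau,y)$ is at most $\Psi(\tau,y)-L(\theta'-\theta)^2/2$ at any $\theta'$. Subtract $\theta'(z-y)$ and maximize over $\theta'$.

We claim that w.o.p., for all $0\le j\le n$,
\begin{equation}\label{induct}
H_{t_j}(y)\le\Psi(t_j,y)+(n+j)\alpha\qquad\text{whenever }|y-x|\le(n-j)r,
\end{equation}
with $y$ restricted to $y\ge0$ if $\rho=\infty$. We argue by induction on $j$. Only polynomially many events are used, each holding w.o.p.

For $j=0$, we have $H_0(y)\le\max_{\lambda\le\theta\le M}(-\theta y)+t^{3/4}$ w.o.p. This suffices, since $n\alpha\ge t^{77/100}$.

Assume \eqref{induct} for $j$, and let $|y-x|\le(n-j-1)r$. If $\rho=\infty$, suppose for now that $y\ge r$. Let $\theta$ be the maximizer at $(t_j,y)$, which is deterministic. As $s\le\sqrt t$, we have $r^2/(2L)\le\alpha/3$ for large $t$. By Lemma \ref{stat}, w.o.p.
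\begin{align*}
H^\theta_{t_j}(z)-H^\theta_{t_j}(y)&\ge-\theta(z-y)-\alpha/3\qquad(|z-y|\le r),\\
H^\theta_{t_{j+1}}(y)-H^\theta_{t_j}(y)&\le sF(\theta)+\alpha/3 .
\end{align*}
The first of these bounds, \eqref{psi2} and \eqref{induct} give
\[
H_{t_j}(z)\le H^\theta_{t_j}(z)+c_*\quad(|z-y|\le r),\qquad c_*=\Psi(t_j,y)-H^\theta_{t_j}(y)+(n+j+\tfrac23)\alpha .
\]
At time $t_j$, erase the particles of both processes outside $\Lambda_{y,s}$. The two height functions become constant on each side of the window, so the last inequality holds on all of $\Z$. It persists by Lemma \ref{mono}(b). By Lemma \ref{local}, w.o.p.\ the erasure changes neither current at $y$ during $[t_j,t_{j+1}]$. That lemma applies because $\xi_{t_j}\le\eta^\rho_{t_j}$ if $\rho<\infty$, and $g$ is bounded otherwise. Hence
\[
H_{t_{j+1}}(y)\le H^\theta_{t_{j+1}}(y)+c_*\le\Psi(t_j,y)+sF(\theta)+(n+j+1)\alpha,
\]
and \eqref{psi1} completes the step.

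It remains to treat $\rho=\infty$ and $0\le y<r$. Here $H_{t_{j+1}}(y)\le H_{t_{j+1}}(0)$, which is at most the number of jumps from $-1$ to $0$. These jumps form a Poisson process, so w.o.p.\ their number is at most $pg(\infty)t_{j+1}+t^{3/4}$. On the other hand, taking $\theta=M$,
\[
\Psi(t_{j+1},y)\ge pg(\infty)t_{j+1}-Mr-LM^2/2 .
\]
So \eqref{induct} holds in this case too.

Taking $j=n$ and using \eqref{envelope}, we get $H_t(x)\le th(x/t)+2n\alpha\le th(x/t)+t^{4/5}$ for large $t$.
\end{proof}

\subsection{The strong law}
There are countably many starting sites and countably many finitely supported $d:\Z\to\Z$. So we may fix $y$ and $d$, and take $\xi_0'=(\xi_0+d)^+$. By Lemma \ref{mono}(a), $\|\xi'_t-\xi_t\|_1\le\|d\|_1$ for all $t$. If $\rho<\infty$, put $a=v_-$ and $I=[-4G,4G]$. If $\rho=\infty$, fix any $a\in(0,v_+)$ and put $I=[a,4G]$. Constants may now depend on all these data.

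We examine the time interval $[T,2T]$ for large $T$. Set
\[
n=\lceil T^{1/10}\rceil,\quad s=T/n,\quad t_j=T+js,\quad\omega=7G/n,\quad\beta=T^{-1/20},\quad\eps=T^{-1/100},
\]
and $V_j=X_{t_j}/t_j$. By \eqref{speed}, w.o.p.\ the particle makes at most $3GT$ jumps before time $T$, and at most $3Gs$ jumps in each interval $[t_j,t_{j+1}]$ with $j<n$. Then
\begin{equation}\label{small}
|V_j|\le4G,\qquad|X_t/t-V_j|\le\omega\quad\text{for }t\in[t_j,t_{j+1}].
\end{equation}
Note also that $r/T\le\omega$. Call $v\in I$ \emph{regular} if $u(v-\omega)-u(v+\omega)\le\beta$.

\begin{lemma}\label{follow}
W.o.p., for every $j<n$ such that $V_j$ is regular,
\[
|X_{t_{j+1}}-X_{t_j}-sF'(u(V_j))|\le2\eps s .
\]
\end{lemma}

\begin{proof}
Fix $j$ and an integer $x$ such that $v=x/t_j$ is regular. Let $\theta=\max(u(v),1/s)$, which lies in $[\lambda,\rho]$ for large $T$. Apply Lemma \ref{stat}, and Proposition \ref{hydro} on a neighborhood of $I$. W.o.p., for all $z$ with $|z-x|\le r$,
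\[
\sum_{x-r\le i<z}\big(\xi_{t_j}(i)-\eta^\theta_{t_j}(i)\big)=t_j\int_{(x-r)/t_j}^{z/t_j}(u(v')-\theta)\,dv'+O(T^{4/5})=O(\beta s).
\]
By \eqref{step} and Lemma \ref{mono}(c), the summand changes sign at most once. So the sum of its absolute values over $\Lambda_{x,s}$ is at most three times the largest absolute value of a partial sum. It follows that w.o.p.
\[
\sum_{i\in\Lambda_{x,s}}|\xi'_{t_j}(i)-\eta^\theta_{t_j}(i)|\le C\beta s=o(\eps^4s/\log s).
\]

Now apply Proposition \ref{stab}, translated by $x$, to the pair $(\eta^\theta_{t_j},\xi'_{t_j}\one_{\Lambda_{x,s}})$ and the clocks after time $t_j$. Remove the truncation with Lemma \ref{local}. Since $\eps^4s$ grows like a power of $T$, w.o.p.\ the second class particle added to $\xi'_{t_j}$ at $x$ has, after time $s$, a displacement within $\eps s$ of $sF'(\theta)$. Moreover $|F'(\theta)-F'(u(v))|\le C/s\le\eps$.

We take a union bound over the $O(nT)$ pairs $(j,x)$. On the event $\{X_{t_j}=x\}$, the particle just considered is $X$.
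\end{proof}

From now on we work on the event where \eqref{small} and Lemma \ref{follow} hold.

\emph{Inside the fan.} If $V_j$ is regular and lies in $(a,v_+)$, then $F'(u(V_j))=V_j$ by \eqref{char}. Hence
\begin{equation}\label{slow}
|V_{j+1}-V_j|=\frac{|X_{t_{j+1}}-X_{t_j}-sV_j|}{t_{j+1}}\le\frac{2\eps}n .
\end{equation}
To deal with the other directions we discount the motion near them. Let
\[
\mathcal O=\{v\in(a+\omega,v_+-\omega):u(v-2\omega)-u(v+2\omega)\le\beta\},\qquad\Gamma(v)=\Leb(\mathcal O\cap(-\infty,v]).
\]
Since $u$ is monotone and bounded near $[a,v_+]$, we have $\int_a^{v_+}[u(v-2\omega)-u(v+2\omega)]\,dv\le C\omega$. So $\Leb([a,v_+]\setminus\mathcal O)\le C\omega/\beta\le C\eps$. If $\pi$ denotes the projection of $\R$ onto $[a,v_+]$, this gives
\[
|\Gamma(v)-(\pi(v)-a)|\le C\eps\qquad\text{for all }v\in\R .
\]
Suppose that $\Gamma(V_{j+1})\ne\Gamma(V_j)$. By \eqref{small}, $V_j$ is then within $\omega$ of a point of $\mathcal O$. So $V_j$ is regular and lies in $(a,v_+)$, and \eqref{slow} applies. As $\Gamma$ is $1$-Lipschitz, $|\Gamma(V_{j+1})-\Gamma(V_j)|\le2\eps/n$ for \emph{every} $j<n$. Summing over $j$ and using \eqref{small} again, we obtain
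\begin{equation}\label{inside}
\sup_{T\le t\le2T}|\pi(X_t/t)-\pi(X_T/T)|\le CT^{-1/100}.
\end{equation}

\emph{Outside the fan.} Let $Y_t=(X_t-v_+t)^+$. If $V_j>v_++\omega$, then $V_j$ is regular, and Lemma \ref{follow} and \eqref{char} give $Y_{t_{j+1}}\le Y_{t_j}+2\eps s$. Otherwise $Y_{t_{j+1}}\le Cs$ by \eqref{small}. Therefore
\begin{equation}\label{outside}
\sup_{T\le t\le2T}Y_t\le Y_T+CT^{99/100}.
\end{equation}
If $\rho<\infty$, the last line of \eqref{char} gives the same bound for $(v_-t-X_t)^+$.

\emph{Passing to the limit.} By the Borel--Cantelli lemma, almost surely \eqref{inside} and \eqref{outside} hold for $T=2^i$ and all large $i$. Summing geometric series, we see that $\pi(X_t/t)$ converges with error $O(t^{-1/100})$, and that $Y_t=O(t^{99/100})$. If $\rho<\infty$, the same bound holds at the left edge, so $X_t/t-\pi(X_t/t)=O(t^{-1/100})$. This proves the assertions on $X_t$ in that case.

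If $\rho=\infty$, we conclude that $\max(X_t/t,a)$ converges with error $O(t^{-1/100})$ to a limit in $[a,v_+]$, for every rational $a\in(0,v_+)$. Since $X_t\ge\min(y,-1)$, the ratio $X_t/t$ converges to some $U\in[0,v_+]$. If $U>0$, choosing $a<U$ gives the rate.

\emph{The current.} Let $I'\subset(0,\infty)$ be a compact interval. By Proposition \ref{hydro} and the Borel--Cantelli lemma, almost surely $\sup_{x/t\in I'}|H_t(x)/t-h(x/t)|\to0$ along integer times. The number of jumps across a given bond in a unit time interval has uniformly bounded moments of all orders. Indeed, it is dominated by the corresponding number for $\eta^\rho$, or by a Poisson variable if $\rho=\infty$. So the convergence holds along all times. The height functions of $\xi$ and $\xi'$ differ by at most $\|d\|_1$, by Lemma \ref{mono}(b). Since $h$ is continuous, $J_2(t)/t\to h(U)=F(u(U))-Uu(U)$ on $\{U>0\}$. \qed

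\section{Proof of Theorem \ref{law}}

\subsection{The identity for the speeds}
Fix $x\ge1$ and let $f_t(\zeta)=\E[J_t(x)\mid\xi_0=\zeta]$. Then $\partial_yf_t(\zeta)$ is the probability that the particle added to $\zeta$ at $y$ is in $[x,\infty)$ at time $t$, minus $\one\{y\ge x\}$. By \eqref{speed} it decays exponentially in $|y|$. As in Section 3, the backward equation holds, now in the form
\[
f_t(\zeta)=\int_0^t\big[pg(\zeta(x-1))-qg(\zeta(x))+\mathcal Lf_\tau(\zeta)\big]d\tau .
\]
Let $\ph_y=\tilde g(\rho)$ for $y<0$ and $\ph_y=\tilde g(\lambda)$ for $y\ge0$. Under the law of $\xi_0$, identity \eqref{ibp} holds at $y$ with $\ph=\ph_y$, also when $\rho=\infty$. Therefore
\[
\E\,\mathcal Lf_\tau(\xi_0)=\sum_y(p\ph_{y-1}+q\ph_{y+1}-\ph_y)\,\E\,\partial_yf_\tau(\xi_0).
\]
Only $y=0$ and $y=-1$ contribute, and we get
\[
\E J_t(x)=tF(\lambda)+(\tilde g(\rho)-\tilde g(\lambda))\int_0^t\big[p\,\PP(X^0_\tau\ge x)-q\,\PP(X^{-1}_\tau\ge x)\big]d\tau .
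\]

Put $t=bx$ with $b>0$, divide by $x$, and let $x\to\infty$. The variables $J_{bx}(x)/x$ are bounded in $L^2$, and by Proposition \ref{hydro} they converge in probability to $b\,h(1/b)+\lambda$. Let $\Theta(v)$ be the left side of \eqref{lawid}. Theorem \ref{main} and dominated convergence give
\[
b\,h(1/b)+\lambda=bF(\lambda)+(\tilde g(\rho)-\tilde g(\lambda))\int_0^b\Theta(1/\tau)\,d\tau .
\]
For almost every $b$, the derivative of the left side is $h(v)+vu(v)=F(u(v))$, where $v=1/b$. This proves \eqref{lawid} for almost every $v>0$. Both sides are right-continuous, so it holds for all $v>0$.

Now let $\rho=\infty$. As $v\downarrow0$, $h(v)$ tends to $\kappa g(\infty)$, and $h(v)\le F(u(v))\le\kappa g(\infty)$. So \eqref{lawid} gives $\PP(U^0>0)=\kappa/p=1-q/p$. If $q=0$ there is nothing more to prove. If $q>0$, then $(q/p)^{X^0_t+1}$ is a bounded martingale. Hence $X^0_t$ has a limit $X^0_\infty\in\{-1,0,1,\dots\}\cup\{\infty\}$, and
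\[
q/p=\E\big[(q/p)^{X^0_\infty+1}\big]\le\PP(X^0_\infty<\infty)\le\PP(U^0=0)=q/p .
\]
Both inequalities are thus equalities. This means that the events $\{X^0_\infty=-1\}$, $\{X^0_\infty<\infty\}$ and $\{U^0=0\}$ coincide almost surely. \qed

\subsection{Proof of Corollary \ref{const}}
We obtain a second linear relation from an identity of Bal\'azs and Nagy \cite{BN}, whose short proof we recall. It holds for every $g$ and every $\rho<\infty$. Let $\hat\PP$ refer to the initial condition \eqref{step} with the occupation of the origin resampled from
\[
\hat\mu(k)=\frac{\PP(\eta^\lambda_0(0)\le k<\eta^\rho_0(0))}{\rho-\lambda},
\]
and with the second class particle added at the origin. Theorem \ref{main} applies, since this is a finite perturbation of $\xi_0$.

Raising $\xi_0(0)$ from $\eta^\lambda_0(0)$ to $\eta^\rho_0(0)$, one particle at a time, translates the law of $\xi_0$ by one site. Hence
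\[
\E\xi_t(x-1)-\E\xi_t(x)=(\rho-\lambda)\,\hat\PP(X_t=x).
\]
By \eqref{speed}, $\E\xi_t(x)\to\lambda$ as $x\to\infty$. So $(\rho-\lambda)\hat\PP(X_t\ge x)=\E\xi_t(x-1)-\lambda$. Average over $x$ in an interval $[v_1t,v_2t]$ and let $t\to\infty$. Proposition \ref{hydro}, the bound $\xi_t\le\eta^\rho_t$ and right-continuity give
\begin{equation}\label{BNlaw}
(\rho-\lambda)\,\hat\PP(U>v)=u(v)-\lambda .
\end{equation}

For the constant rate, $\tilde g(\theta)=\theta/(1+\theta)$ and the marginals are geometric, with $\PP(\eta^\theta_0(0)>k)=\theta\mu_\theta(k)$. Thus $(\rho-\lambda)\hat\mu=\rho\mu_\rho-\lambda\mu_\lambda$. If the occupation of the origin has law $\mu_\lambda$, the speed has the law of $U^0$. If it has law $\mu_\rho$, then by translation the speed has the law of $U^{-1}$. So \eqref{BNlaw} reads
\[
\rho\,\PP(U^{-1}>v)-\lambda\,\PP(U^0>v)=u(v)-\lambda,
\]
while \eqref{lawid} reads
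\[
p\,\PP(U^0>v)-q\,\PP(U^{-1}>v)=\frac{\kappa(1+\rho)(u(v)-\lambda)}{(\rho-\lambda)(1+u(v))}.
\]
Since $p\rho-q\lambda>0$, we can solve this system, which gives the stated formula. The expressions for $v_\pm$ and $u$ follow from $F'(\theta)=\kappa/(1+\theta)^2$. \qed

\end{document}
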